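\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,tcolorbox,enumitem}
\usepackage[ruled]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}
\newtheorem{fact}{Fact}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\alg}{\textsc{ALG}}
\newcommand{\opt}{\textsc{OPT}}
\newcommand{\ho}{\textsc{Highest-Offer}}
\newcommand{\bl}{\textsc{Brick-Laying}}
\newcommand{\define}{\coloneqq}

\title{Optimal Online Allocation of Indivisible Resources\\ with Arbitrary Valuations}
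\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Indivisible resources arrive online, under polymatroid constraints, and must be assigned to agents. When all resources are alike, the \bl{} algorithm is known to be minimax optimal. We let resources differ and let each agent have an arbitrary valuation or cost function. For every class of such functions, we show that the optimal deterministic competitive ratio is the value of a linear program about a \emph{single} agent. Its primal solutions give hard instances. Its dual solutions give an optimal algorithm, in which agents make offers based on their own holdings and the highest offer wins.

We solve this program for AdWords. If bids are at most an $R$ fraction of budgets, for any real $R\in(0,1]$, the optimal deterministic ratio is $(R+\E\min\{1-R,Y_R\})/(1+R)$, where $Y_R$ is an explicit compound geometric variable. This exceeds $1/2$ for every $R<1$ and equals $1-(1+1/b)^{-b}$ at $R=1/b$. The guarantee extends to sums of budgeted valuations. For those, at $R=1/b$, we show that it is optimal even among randomized algorithms facing an oblivious adversary. We also obtain exact ratios for replicated gross substitutes and for submodular valuations of bounded curvature.
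\end{abstract}

\section{Introduction}
Which online allocation algorithm is best when resources cannot be split? Deo-Campo Vuong \cite{Deo26} answers this for identical resources and an adaptive adversary: giving each resource to a least-loaded eligible agent is minimax optimal for every Schur-monotone objective. That answer relies on describing an agent by one integer, her load. In many applications, however, resources have different sizes, agents disagree on their worth, and one resource can substitute for another. Three examples follow.

\begin{quote}
\noindent\textbf{AdWords \cite{MSVV07}:} Advertisers bid on arriving queries. Each pays the sum of her winning bids, up to her budget. Bids are at most an $R$ fraction of the budget.

\noindent\textbf{Online Multi-Coverage:} Each resource covers some of an agent's requirements. She gains one unit each time a requirement is covered, up to $b$ times per requirement.

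\noindent\textbf{Online Allocation to Teams:} Each agent is a team of $b$ members with a common gross substitutes valuation. A team divides its resources among its members optimally.
\end{quote}

Tight ratios for such problems are usually found one problem at a time, and often only in the limit of infinitesimal resources. Devanur and Jain \cite{DJ12} observed that the optimal algorithm and the hard instance then appear to be dual to each other. We prove such a duality for indivisible resources and \emph{all} valuations. It needs no submodularity, convexity or smallness assumption. We then use it to find the exact deterministic ratio of each problem above.

\subsection{Setting}
There are $n$ agents. Agent $i$ has a set $X_i$ of \emph{labels}, possibly infinite. A label describes what a resource means to her, such as a bid or a set of covered requirements. Her valuation $f_i$ is a nonnegative function on finite multisets of labels and is known in advance.

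In round $t$, the adversary presents a finite set $E_t$ of \emph{options} $(i,x)$ with $x\in X_i$, together with a discrete polymatroid
\[
P_t=\{y\in\Z_{\ge0}^{E_t}\mid y(A)\le r_t(A)\text{ for all }A\subseteq E_t\}.
\]
Here $r_t$ is integer-valued, normalized, monotone and submodular. The algorithm irrevocably chooses a \emph{basis}, meaning a vector $y\in P_t$ with $y(E_t)=r_t(E_t)$. Agent $i$ receives $y(i,x)$ copies of label $x$. A round of rank one is a single resource with a list of eligible options.

The \emph{history} $\sigma_i$ of agent $i$ is the sequence of labels she has received. The algorithm orders the labels within a round. We evaluate a valuation on a sequence by ignoring its order. A \emph{hindsight allocation} is any choice of one basis per round, and we write $O_i$ for the multiset it gives to agent $i$. Let $\alg=\sum_i f_i(\sigma_i)$, and let $\opt$ be the maximum of $\sum_i f_i(O_i)$ over hindsight allocations. An algorithm is \emph{$\alpha$-competitive} for a class $\calF$ if $\alg\ge\alpha\,\opt$ on every instance with valuations in $\calF$. For cost functions, $\opt$ is the minimum and we require $\alg\le\alpha\,\opt$.

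We treat both cases through scores. A \emph{score} is any real function $u(\sigma,O)$ of a history and a multiset of labels. An algorithm \emph{secures} the scores $u_1,\dots,u_n$ if
\[
\sum_{i\in[n]}u_i(\sigma_i,O_i)\ge0
\]
on every instance and for every hindsight allocation. Being $\alpha$-competitive means securing $f_i(\sigma)-\alpha f_i(O)$ for valuations, and $\alpha f_i(O)-f_i(\sigma)$ for costs.

\subsection{Balanced Lotteries}
Consider a run from the viewpoint of one agent. She receives some resources from the algorithm. She is also assigned some resources in hindsight, and each of those arrives while she holds some prefix of her final history. We write $s\sqsubseteq\sigma$ if $s$ is a prefix of $\sigma$, possibly empty or all of $\sigma$, and $sx$ for $s$ followed by $x$.

\begin{definition}[Record]
A record over $X$ is a pair $(\sigma,\tau)$. Here $\sigma$ is a finite sequence of labels, and $\tau$ is a finite multiset of pairs $(s,x)$ with $s\sqsubseteq\sigma$ and $x\in X$. We write $\tau(s,x)$ for the multiplicity of $(s,x)$, and $\bar\tau$ for the multiset of second coordinates of $\tau$. The accepted pairs of $\sigma$ are $\acc(\sigma)\define\{(s,x)\mid sx\sqsubseteq\sigma\}$.
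\end{definition}

Suppose that every resource is eligible only for agents with one common history $s$, and has one common label $x$ for all of them. Then the algorithm and the hindsight allocation use each pair $(s,x)$ equally often. The next definition keeps only this property.

\begin{tcolorbox}
\begin{definition}[Balanced Lottery]
A balanced lottery is a finitely supported distribution on records $(\sigma,\tau)$ such that
\[
\E[\tau(s,x)]=\Pr[sx\sqsubseteq\sigma]\qquad\text{for every history $s$ and label $x$.}
\]
\end{definition}
\end{tcolorbox}

\subsection{Highest-Offer}
An \emph{offer rule} is a real function $\pi(s,x)$ of a history and a label. For a multiset $M$ of such pairs, $\pi(M)$ is the sum of $\pi$ over $M$. Given one offer rule per agent, Algorithm~\ref{alg:ho} builds each basis one unit at a time. With a single label and $\pi(s,x)=-|s|$, it always serves a least-loaded eligible agent, as \bl{} does.

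\begin{algorithm}[ht]
\SetAlgoNoLine
\KwIn{A polymatroid $P_t$ on options $E_t$, histories $\sigma_i$, and offer rules $\pi_i$.}
\KwOut{A basis $y$ of $P_t$.}
Set $y\gets0$, and let $\chi_e$ denote the unit vector of option $e$\;
\While{$y$ is not a basis}{
Among the options $e=(i,x)$ with $y+\chi_e\in P_t$, choose one maximizing $\pi_i(\sigma_i,x)$\;
Set $y\gets y+\chi_e$ and $\sigma_i\gets\sigma_ix$\;
}
\Return $y$\;
\caption{\ho}\label{alg:ho}
\end{algorithm}

\begin{definition}[Certificate]
An offer rule $\pi$ certifies a score $u$ if
\begin{equation}\label{eq:cert}
\pi(\acc(\sigma))-\pi(\tau)\le u(\sigma,\bar\tau)\qquad\text{for every record }(\sigma,\tau).
\end{equation}
\end{definition}

\subsection{Main Result}

\begin{tcolorbox}
\begin{theorem}[Single-Agent Duality]\label{thm:dual}
For every label set $X$ and every score $u$, the following are equivalent.
\begin{enumerate}[label=(\roman*),nosep]
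\item For every $n$, some deterministic algorithm secures $u$ for $n$ agents who all have score $u$.
\item Every balanced lottery satisfies $\E[u(\sigma,\bar\tau)]\ge0$.
\item Some offer rule certifies $u$.
\end{enumerate}
Moreover, if each agent $i$ uses a rule that certifies her own score $u_i$, then \ho{} secures $u_1,\dots,u_n$.
\end{theorem}
\end{tcolorbox}

\begin{corollary}[Optimal Ratios]\label{cor:ratio}
For every class $\calF$ of valuations, the optimal deterministic competitive ratio is
\[
\inf_{f\in\calF}\ \inf_{\text{balanced lotteries}}\ \frac{\E f(\sigma)}{\E f(\bar\tau)},
\]
where ratios $0/0$ are omitted. For cost functions, both infima become suprema. Whenever the ratio is finite, \ho{} attains it with suitable offer rules. No randomized algorithm does better against an adaptive adversary.
\end{corollary}

Our main application is AdWords. Fix $R\in(0,1]$ and put $k=\lfloor1/R\rfloor$. The list
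\[
B_R\define(\underbrace{R,\dots,R}_{k},\ 1-kR)
\]
is the most unequal way to fill a unit budget with bids of size at most $R$. Its last entry may be zero. Define $Y_R$ by starting from zero and repeating the following step: stop with probability $1/(k+2)$, and otherwise add a uniformly random entry of $B_R$.

Call a valuation \emph{$R$-budgeted} if it has the form $f(S)=c\cdot\min\{1,\sum_{x\in S}\delta(x)\}$ with $c\ge0$ and $\delta(x)\in[0,R]$. These are the valuations of AdWords with bid-to-budget ratio at most $R$.

\begin{tcolorbox}
\begin{theorem}[AdWords at Every Bid Size]\label{thm:adwords}
For every $R\in(0,1]$, the optimal deterministic competitive ratio for $R$-budgeted valuations is
\[
\rho(R)\define\frac{R+\E\min\{1-R,\,Y_R\}}{1+R}.
\]
The same holds for sums of $R$-budgeted valuations. In particular, $\rho(1/b)=1-(1+1/b)^{-b}$ for every integer $b\ge1$, and $\rho(R)=\frac{2+R}{3(1+R)}$ for $R\ge1/2$.
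\end{theorem}
\end{tcolorbox}

The table compares $\rho(R)$ with the guarantee $(1-R)\bigl(1-(1+R)^{-1/R}\bigr)$ of Buchbinder, Jain and Naor \cite{BJN07}. The greedy algorithm guarantees $1/2$ for all $R$ \cite{LLN06}.
\begin{center}
\begin{tabular}{lcccccc}
\toprule
$R$ & $3/4$ & $2/3$ & $1/2$ & $2/5$ & $1/3$ & $1/10$\\
\midrule
Guarantee of \cite{BJN07} & $0.131$ & $0.178$ & $0.278$ & $0.341$ & $0.385$ & $0.553$\\
Optimal ratio $\rho(R)$ & $0.524$ & $0.533$ & $0.556$ & $0.569$ & $0.578$ & $0.614$\\
\bottomrule
\end{tabular}
\end{center}

A \emph{$b$-multi-coverage} valuation has the subsets of a finite set $\Omega$ as labels. Up to scaling, it is $f(S)=\sum_{\omega\in\Omega}\min\{b,|\{x\in S\mid\omega\in x\}|\}$. This is a sum of $(1/b)$-budgeted valuations. For this class, weakening the adversary does not help.

\begin{theorem}[Oblivious Adversaries]\label{thm:oblivious}
For every integer $b\ge1$, no randomized algorithm for $b$-multi-coverage valuations has a competitive ratio above $1-(1+1/b)^{-b}$ against an oblivious adversary, even with unlimited computation. Hence \ho{} is optimal among all online algorithms for this class.
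\end{theorem}

\noindent\textbf{Discussion of Results:}
\begin{itemize}[nosep]
\item An algorithm may in principle use the entire past and compare agents in any way. By Theorem~\ref{thm:dual}, this freedom never improves the ratio. Each agent's rule can be designed from her own valuation alone. The hard instances use only rounds of rank one, so polymatroids do not strengthen the adversary for any valuation class.
\item Appendix~\ref{app:more} gives further exact ratios. They are $1-(1+1/b)^{-b}$ for teams with gross substitutes valuations, $1-c/2$ for submodular valuations of curvature $c$, and $\rho(R)$ for generalized assignment with fractional disposal.
\item The results have three limits. First, they concern the worst case over $n$ and objectives that are sums over agents. The theorem of \cite{Deo26} is exact for each $n$ and allows non-separable objectives, so ours does not contain it. Second, the general existence proof for certificates gives no running time bound, although all our applications have explicit rules. Third, we do not determine the optimal \emph{randomized} ratio against oblivious adversaries for AdWords or edge-weighted matching. Theorem~\ref{thm:oblivious} needs many budgets per agent.
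\end{itemize}

\subsection{Related Work}
Online matching begins with \cite{KVV90}. Kalyanasundaram and Pruhs \cite{KP00} proved that $1-(1+1/b)^{-b}$ is the optimal deterministic ratio for $b$-matching. This already gives the impossibility half of Theorem~\ref{thm:adwords} at $R=1/b$. The same ratio is attained for Display Ads with capacity $b$ in \cite{FKMMP09}. For AdWords, $1-1/e$ is optimal as $R\to0$ \cite{MSVV07,BJN07}, and this extends to polymatroid budgets \cite{HJPSZ24}. Discounting a bid according to the budget already spent is the idea of \cite{MSVV07}. Theorem~\ref{thm:adwords} finds the right discount for each $R$.

Majorization minimax-optimality was introduced for divisible resources in \cite{BDK26a}, proved for indivisible ones in \cite{Deo26}, and developed further in \cite{BDK26b}. Our observation that polymatroid rounds are no harder than single resources extends one made in \cite{Deo26}.

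Duality between algorithms and hard instances has several precedents. Devanur and Jain \cite{DJ12} treat divisible resources with concave returns. Azar, Cohen and Roytman \cite{ACR17} derive online lower bounds from linear programming duality. Closest in method is the work on congestion and resource allocation games, where tolls or utilities are designed by linear programs whose duals describe tight instances \cite{BV17,PCM20,KCGM24}. There, the value of a resource is a function of a scalar load. In particular, \cite{KCGM24} obtains $1-c/2$ for greedy play in that model. Theorem~\ref{thm:dual} allows arbitrary functions of an agent's holdings and compares against all deterministic algorithms.

Against oblivious adversaries, randomization beats $1/2$ for AdWords with unrestricted bids \cite{HZZ20}, but cannot reach $1-1/e$ \cite{PZ26}. For edge-weighted matching with free disposal it reaches $0.6$ \cite{FH26}. Kapralov, Post and Vondr\'ak \cite{KPV13} showed that no polynomial-time algorithm beats $1/2$ for coverage valuations unless $\mathrm{NP}=\mathrm{RP}$. Theorem~\ref{thm:oblivious} needs no complexity assumption, but uses exponentially many requirements. Offline multi-coverage is studied in \cite{BFGG20}.

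\section{Proof Overview and an Illustrative Example}\label{sec:overview}
The proof of Theorem~\ref{thm:dual} has three steps. Lemma~\ref{lem:secure} shows that certificates suffice: every hindsight unit can be paired with a step at which it was available, and the algorithm accepted an offer at least as high at that step. Lemma~\ref{lem:farkas} shows that balanced lotteries are the only obstruction to the linear system \eqref{eq:cert}. Lemma~\ref{lem:force} shows that an adversary can force any balanced lottery on a large population.

The last step needs the most care. The adversary can easily force the right distribution of histories, by offering each resource only to agents with equal histories. However, a record may ask for a hindsight resource at a history $s$ that the agent later leaves. She is eligible for that resource only if it arrives before she leaves, and the algorithm decides who leaves first. We therefore divide the departures from $s$ into epochs and treat each epoch's agents as a separate population from then on. All epochs then make the same hindsight requests, and each can be served from the resources of the epoch before it.

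Our applications need only lotteries of the following simple kind.

\begin{definition}[Bundle Lottery]
Fix a depth $L$ and a nonempty finite list $B(s)$ of labels for each history $s$. Start from the empty history. At a history $s$ of length less than $L$, choose uniformly among $|B(s)|+1$ outcomes. Each entry $x$ of $B(s)$ is an outcome that moves to $sx$. The remaining outcome stops with $\sigma=s$ and $\tau=\{(s,x)\mid x\in B(s)\}$, counted with multiplicity. At length $L$, stop with $\sigma=s$ and $\tau=\emptyset$.
\end{definition}

\begin{observation}\label{obs:bundle}
Every bundle lottery is balanced.
\end{observation}
\begin{proof}
Suppose that $|s|<L$ and that $x$ occurs $m$ times in $B(s)$. Then both $\E[\tau(s,x)]$ and $\Pr[sx\sqsubseteq\sigma]$ equal $\Pr[s\sqsubseteq\sigma]\cdot m/(|B(s)|+1)$. For $|s|\ge L$, both are zero.
\end{proof}

\subsection{Bids of at Most Two Thirds: an AdWords Example}
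Take a unit budget and $R=2/3$. Use the bundle $(\frac23)$ at the empty history and the bundle $(\frac23,\frac13)$ at every other history. As $L\to\infty$, the outcomes are as follows.
\begin{center}
\begin{tabular}{lccc}
\toprule
Number of bids received & $0$ & $1$ & at least $2$\\
\midrule
Probability & $1/2$ & $1/6$ & $1/3$\\
Online value $f(\sigma)$ & $0$ & $2/3$ & $1$\\
Hindsight value $f(\bar\tau)$ & $2/3$ & $1$ & $1$\\
\bottomrule
\end{tabular}
\end{center}
The expectations are $4/9$ and $5/6$, so no deterministic algorithm beats $8/15$. Note that the hard instance leaves half of the budgets unfilled even in hindsight.

The matching rule offers $8/15$ per unit of spending in the first two thirds of the budget, and $1/3$ per unit in the last third. For example, an agent who ends with spending $2/3$ has value exceeding her accepted offers by $\frac23\cdot\frac7{15}=\frac{14}{45}$. She would still offer $1/9$ for each of the bids $\frac23$ and $\frac13$. These amounts add up to $8/15$, so \eqref{eq:cert} is tight for this record. In the formal proof, majorization reduces all hindsight bundles to $B_R$.

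\section{Single-Agent Duality: Formal Proofs}\label{sec:proofs}

\begin{lemma}[Certificates Suffice]\label{lem:secure}
If $\pi_i$ certifies $u_i$ for every $i$, then \ho{} secures $u_1,\dots,u_n$.
\end{lemma}
\begin{proof}
Fix a hindsight allocation. Consider a round with polymatroid $P$ of rank $r$ and hindsight basis $y^*$. Let $0=y^0,y^1,\dots,y^r$ be the successive vectors of Algorithm~\ref{alg:ho}.

We first list the units of $y^*$ as options $o_1,\dots,o_r$ with $y^{j-1}+\chi_{o_j}\in P$ for all $j$. Put $z^r=y^*$ and work downward in $j$. The vector $z^j\in P$ has $j$ units, while $y^{j-1}$ has $j-1$. Fact~\ref{fact:aug} gives an option $o_j$ with $z^j(o_j)>0$ and $y^{j-1}+\chi_{o_j}\in P$. Put $z^{j-1}=z^j-\chi_{o_j}$.

If $o_j=(i,x)$ and agent $i$ has history $s$ just before step $j$, add $(s,x)$ to $\tau_i$. Doing this in every round produces records $(\sigma_i,\tau_i)$ with $\bar\tau_i=O_i$. Since $o_j$ was available at step $j$, the offer accepted at that step is at least $\pi_i(s,x)$. Summing over all steps and using \eqref{eq:cert},
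\[
\sum_i u_i(\sigma_i,O_i)\ \ge\ \sum_i\pi_i(\acc(\sigma_i))-\sum_i\pi_i(\tau_i)\ \ge\ 0.\qedhere
\]
\end{proof}

\begin{lemma}[Certificates Exist]\label{lem:farkas}
If $\E[u(\sigma,\bar\tau)]\ge0$ for every balanced lottery, then some offer rule certifies $u$.
\end{lemma}
\begin{proof}
Each record gives one linear inequality \eqref{eq:cert} in finitely many of the variables $\pi(s,x)$. Suppose that finitely many of these inequalities have no common solution. By Fact~\ref{fact:farkas}, there are nonnegative weights on their records under which every variable cancels and the weighted sum of scores is negative. After normalization, these weights form a balanced lottery with negative expected score. This is a contradiction, so every finite subsystem is solvable.

We pass to the full system by compactness. Define, by induction on $|s|$,
\[
c(s,x)\define c(\acc(s))+\max\{|u(sx,\emptyset)|,\ |u(s,\{x\})|\},
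\]
and let $C\define\prod_{(s,x)}[-c(s,x),c(s,x)]$. This set is compact by Tychonoff's theorem. The inequalities of the two records $(sx,\emptyset)$ and $(s,\{(s,x)\})$ read
\begin{equation}\label{eq:box}
\pi(\acc(s))-u(s,\{x\})\ \le\ \pi(s,x)\ \le\ u(sx,\emptyset)-\pi(\acc(s)).
\end{equation}
Given finitely many records, let $J$ be the set of pairs occurring in $\acc(\sigma)$ or $\tau$ for one of them. If $(s,x)\in J$, then $\acc(s)\subseteq J$. Add \eqref{eq:box} for all pairs in $J$, solve the resulting finite system, and set $\pi=0$ outside $J$. Induction on $|s|$ in \eqref{eq:box} gives $|\pi(s,x)|\le c(s,x)$. Thus the closed subsets of $C$ defined by \eqref{eq:cert} have the finite intersection property. Any point in their intersection is a certificate.
\end{proof}

\begin{lemma}[Balanced Lotteries Can Be Forced]\label{lem:force}
Let $u$ be a score, $\mu$ a balanced lottery, and $\varepsilon>0$. There are an $n$ and an adaptive adversary, using only rounds of rank one, with the following property. Whatever choices the algorithm makes, some hindsight allocation satisfies
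\[
\frac1n\sum_{i\in[n]}u(\sigma_i,O_i)\le\E_\mu[u(\sigma,\bar\tau)]+\varepsilon.
\]
\end{lemma}
\begin{proof}
The balanced lotteries supported within a fixed finite set of records form a rational polytope, in which rational points are dense. So we may assume that $\mu$ has rational probabilities. Let $p(s)\define\Pr_\mu[s\sqsubseteq\sigma]$. Let $\calT$ be the finite tree of histories with $p(s)>0$, and let $d$ be its depth. Fix an integer $K\ge2$.

\medskip\noindent\emph{The instance.}
We define a procedure $\textsc{Play}(G,s)$ for a group $G$ of agents who all have history $s\in\calT$. It has $K$ epochs. In epoch $j$, for each label $x$ with $sx\in\calT$, it releases
\[
m_x\define\frac{|G|\,p(sx)}{K\,p(s)}
\]
resources, one at a time. The options of each resource are the pairs $(i,x)$ for the agents $i\in G$ whose history is still $s$. There is always such an agent, because the call releases at most $|G|$ resources in total. Let $G_{j,x}$ be the set of agents who receive these $m_x$ resources. We say that they \emph{leave} in epoch $j$. The members of $G$ who receive nothing in the $K$ epochs \emph{stay}. After the last epoch, the procedure calls $\textsc{Play}(G_{j,x},sx)$ for every $j$ and $x$.

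The adversary runs $\textsc{Play}$ on all $n$ agents and the empty history. All group sizes are rational multiples of $n$ that do not depend on the algorithm. We choose $n$ so that these sizes, and the finitely many counts below, are integers.

\medskip\noindent\emph{Assigning records.}
Every agent stays in exactly one call, and the history of that call is her final history. The call $(G,s)$ has $|G|\Pr_\mu[\sigma=s]/p(s)$ agents who stay. If there are any, give them records in the exact proportions of $\mu(\cdot\mid\sigma=s)$. Every agent $i$ now has a record $(\sigma_i,\tau_i)$ whose first coordinate is her actual history.

For every call $(G,s)$, the records of the members of $G$ have empirical distribution $\mu(\cdot\mid s\sqsubseteq\sigma)$. This follows by induction from the leaves of $\calT$, since the groups $G_{1,x},\dots,G_{K,x}$ together make up a $p(sx)/p(s)$ fraction of $G$. In particular, the whole population has empirical distribution $\mu$.

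\medskip\noindent\emph{The hindsight allocation.}
Fix a call $(G,s)$ and a label $x$. Say that agent $i\in G$ \emph{requests} $\tau_i(s,x)$ resources with label $x$ from this call. An agent belongs to exactly one call for each prefix of her history, so her requests over all calls add up to $\bar\tau_i$. As $\tau(s,x)=0$ unless $s\sqsubseteq\sigma$, balance shows that the number of requests is
\[
|G|\cdot\frac{\E_\mu[\tau(s,x)]}{p(s)}=\frac{|G|\,p(sx)}{p(s)}.
\]
This is zero if $sx\notin\calT$, and is $Km_x$ otherwise.

For each label $x'$, the groups $G_{1,x'},\dots,G_{K,x'}$ have equal sizes and equal empirical distributions. Hence the agents leaving in epoch $j$ make a number $\ell_x$ of requests that does not depend on $j$. It follows that $\ell_x\le m_x$, and that the agents who stay make $K(m_x-\ell_x)$ requests. Allocate the resources with label $x$ from this call as follows.
\begin{itemize}[nosep]
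\item From every epoch, use $m_x-\ell_x$ resources for the requests of the agents who stay.
\item For $j<K$, use the other $\ell_x$ resources of epoch $j$ for the requests of the agents who leave in epoch $j+1$.
\item Give the other $\ell_x$ resources of epoch $K$ to the agents who received them from the algorithm.
\end{itemize}
In each case the recipient still had history $s$ when the resource arrived. So this is a valid hindsight allocation.

\medskip\noindent\emph{The error.}
Call an agent \emph{exceptional} if she leaves some call in epoch $1$ or $K$. Every other agent has $O_i=\bar\tau_i$. The groups at a given depth are disjoint, and at most a $1/K$ fraction of a group leaves in any epoch. So at most $2dn/K$ agents are exceptional. For every agent, $O_i$ is contained in the multiset sum of $\bar\tau_i$ and $\sigma_i$. Hence $|u(\sigma_i,O_i)|$ and $|u(\sigma_i,\bar\tau_i)|$ are at most a constant $M$ depending only on $u$ and $\mu$. The average score is therefore within $4dM/K$ of $\E_\mu[u(\sigma,\bar\tau)]$. Taking $K$ large completes the proof.
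\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
Lemma~\ref{lem:force} shows that (i) implies (ii), and Lemma~\ref{lem:farkas} that (ii) implies (iii). Lemma~\ref{lem:secure} shows that (iii) implies (i), and also gives the last statement.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ratio}]
Use the scores $f(\sigma)-\alpha f(O)$. If $\alpha$ is at most the stated infimum, then (ii) holds for every $f\in\calF$, so \ho{} is $\alpha$-competitive. If $\alpha$ is larger, some $f\in\calF$ has a balanced lottery with negative expected score. Lemma~\ref{lem:force} then forces $\alg<\alpha\,\opt$ for every sequence of choices, and so also for randomized algorithms. For costs, use the scores $\alpha f(O)-f(\sigma)$ in the same way.
\end{proof}

\subsection{AdWords at Every Bid Size}
By scaling, it suffices to study $f(S)=\min\{1,\sum_{x\in S}x\}$ with labels $x\in[0,R]$. Write $B=B_R$, $Y=Y_R$ and $\rho=\rho(R)$. Sums over $a\in B$ count multiplicity. Put
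\[
z_0\define1-R,\qquad v\define\E\min\{z_0,Y\},\qquad \psi_0(z)\define\E(z-Y)^+.
\]
Then $\rho(1+R)=R+v$ and $\psi_0(z_0)=z_0-v$. Our offer rule is
\[
\pi(s,x)\define\psi(z_s)-\psi(z_s-x),
\qquad\text{where}\qquad
\psi(z)\define\begin{cases}\psi_0(z)&z\le z_0,\\ \psi_0(z_0)+\rho\,(z-z_0)&z_0\le z\le1.\end{cases}
\]
Here $z_s\define1-\sum_{x\in s}x$ is the remaining budget, which may be negative.

\begin{lemma}[Budget Potential]\label{lem:psi}
The function $\psi$ is convex, nondecreasing and $\rho$-Lipschitz on $(-\infty,1]$, and $\psi(1)=1-\rho$. For every $z\le1$,
\begin{equation}\label{eq:bundle}
\sum_{a\in B}\bigl(\psi(z)-\psi(z-a)\bigr)\ \ge\ z^+-\psi(z).
\end{equation}
\end{lemma}
\begin{proof}
Conditioning on the first step in the definition of $Y$ gives
\[
(k+2)\,\E g(Y)=g(0)+\sum_{a\in B}\E g(Y+a)
\]
for every bounded function $g$ on $[0,\infty)$. Apply this with $g(y)=(z-y)^+$ and with $g(y)=\mathbf 1\{y<z\}$. Since $B$ has $k+1$ entries, we obtain
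\begin{align}
\sum_{a\in B}\bigl(\psi_0(z)-\psi_0(z-a)\bigr)&=z^+-\psi_0(z)&&\text{for all }z,\label{eq:renew}\\
\sum_{a\in B}\Pr[z-a\le Y<z]&=\Pr[Y\ge z]&&\text{for all }z>0.\label{eq:cross}
\end{align}

The function $\psi_0$ is convex and nondecreasing. Its left derivative at $z_0$ is $p\define\Pr[Y<z_0]$. We claim that $p\le\rho$. If $R=1$, then $p=0$. Otherwise $z_0>0$, and for each $a\in B$,
\[
\psi_0(z_0)-\psi_0(z_0-a)\ \ge\ a\Pr[Y<z_0-a]\ \ge\ ap-R\Pr[z_0-a\le Y<z_0].
\]
Sum this over $B$, whose entries add up to $1$. By \eqref{eq:renew} and \eqref{eq:cross}, we get $v\ge p-R(1-p)$, which rearranges to $p\le\rho$. So $\psi$ is convex with all slopes in $[0,\rho]$. Also $\psi(1)=1-R-v+\rho R=1-\rho$.

Let $D(z)$ be the left side of \eqref{eq:bundle} minus the right side. By \eqref{eq:renew}, $D(z)=0$ for $z\le z_0$. On $[z_0,1]$ we have
\[
D(z)=(k+2)\psi(z)-z-\sum_{a\in B}\psi(z-a).
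\]
This is an affine function minus a convex one, so it is concave. Since $1-a\ge z_0$ for all $a\in B$, we have $D(1)=\rho\sum_{a\in B}a-(1-\psi(1))=0$. A concave function that vanishes at both ends of $[z_0,1]$ is nonnegative there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:adwords}]
\emph{The certificate.} We show that $\pi$ certifies $f(\sigma)-\rho f(O)$. Fix a record $(\sigma,\tau)$, and put $z=z_\sigma$ and $T=f(\bar\tau)$. Then $f(\sigma)=1-z^+$, and the accepted offers telescope:
\begin{equation}\label{eq:accepted}
\pi(\acc(\sigma))=\psi(1)-\psi(z)=1-\rho-\psi(z).
\end{equation}
Let $h(x)\define\psi(z)-\psi(z-x)$. By Lemma~\ref{lem:psi}, $h$ is concave and nondecreasing, with $h(0)=0$ and $h(x)\le\rho x$. Every $(s,x)\in\tau$ has $z_s\ge z$, so convexity of $\psi$ gives $\pi(s,x)\ge h(x)$.

If the bids in $\bar\tau$ add up to more than $1$, decrease them until their sum is $1$. Otherwise, append bids of size at most $R$ and total $1-T$. In both cases, the sum of $h$ over the bids grows by at most $\rho(1-T)$. The new list has sum $1$ and entries in $[0,R]$, so its $j$ largest entries add up to at most $\min\{1,jR\}$. After padding with zeros, it is therefore majorized by $B$. Fact~\ref{fact:karamata} and \eqref{eq:bundle} give
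\[
\pi(\tau)+\rho(1-T)\ \ge\ \sum_{a\in B}h(a)\ \ge\ z^+-\psi(z).
\]
Together with \eqref{eq:accepted}, this gives $\pi(\acc(\sigma))-\pi(\tau)\le1-z^+-\rho T$, which is \eqref{eq:cert}. Condition \eqref{eq:cert} is preserved by nonnegative linear combinations. So a sum of $R$-budgeted valuations is certified by the corresponding sum of offer rules.

\medskip\noindent\emph{The lottery.} Take the bundle lottery that uses $k$ copies of $R$ at the empty history and $B$ at every other history. Let its depth tend to infinity. With probability $1/(k+1)$, it stops at once, with $f(\sigma)=0$ and $f(\bar\tau)=kR$. Otherwise, the agent receives the bid $R$ and then further bids whose total is distributed as $Y$, and $f(\bar\tau)=1$. By bounded convergence,
\[
\frac{\E f(\sigma)}{\E f(\bar\tau)}\ \longrightarrow\ \frac{\frac k{k+1}(R+v)}{\frac{kR}{k+1}+\frac k{k+1}}=\rho.
\]
By Observation~\ref{obs:bundle} and Corollary~\ref{cor:ratio}, no larger ratio is possible. Allowing the algorithm to discard resources changes nothing, since $f$ is monotone and a discarded resource could be given to any eligible agent.

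\medskip\noindent\emph{The special cases.} If $R=1/b$, then $Y$ is a multiple of $1/b$ and $\Pr[Y\ge j/b]=q^j$ with $q=b/(b+1)$. So $v=\frac1b\sum_{j=1}^{b-1}q^j=1-q^{b-1}$ and $\rho=1-q^b$. If $1/2<R<1$, both entries of $B$ are at least $1-R$. So $v=\frac23(1-R)$ and $\rho=\frac{2+R}{3(1+R)}$. The two formulas agree at $R=1/2$ and $R=1$.
\end{proof}

\subsection{Oblivious Adversaries}
An oblivious adversary cannot sort agents by their histories. Instead, we imitate a bundle lottery among the many requirements of each agent.

\begin{proof}[Proof of Theorem~\ref{thm:oblivious}]
Fix integers $n,T,L\ge2$, and put $\varepsilon=1/L$ and $\phi(t)=\min\{1,t/b\}$. Let $\Omega=[L]^{[T]\times[n]}$. Every agent has the valuation
\[
f(S)=\E_{\omega}\,\phi\bigl(|\{x\in S\mid\omega\in x\}|\bigr),
\]
where $\omega$ is uniform in $\Omega$. The instance has $T$ blocks. Each block has $n$ phases, and each phase has $b$ identical resources that may go to any agent. Say that $\omega$ is \emph{marked} in phase $j$ of block $r$ if $\omega_{r,j}=1$. For uniform $\omega$, the marks are independent, each with probability $\varepsilon$.

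Draw independent uniform permutations $\kappa_1,\dots,\kappa_T$ of $[n]$. Agent $i$ \emph{owns} phase $\kappa_r(i)$ of block $r$. Let $D_i(\omega)$ be the first block in which $\omega$ is marked in the phase that $i$ owns, or $\infty$ if there is none. For agent $i$, the resources in phase $j$ of block $r$ have the label
\[
\{\omega\in\Omega\mid\omega_{r,j}=1\text{ and }D_i(\omega)\ge r\}.
\]
The labels in block $r$ depend only on $\kappa_1,\dots,\kappa_{r-1}$. If each phase goes to its owner, agent $i$ covers every $\omega$ with $D_i(\omega)<\infty$ exactly $b$ times. Hence $\opt\ge n\bigl(1-(1-\varepsilon)^T\bigr)$.

Condition on the algorithm's random bits. Let $a_i(r,j)$ be the number of resources it gives to agent $i$ in phase $j$ of block $r$. These numbers are independent of $\kappa_r$, so
\begin{equation}\label{eq:own}
\E\sum_{i}a_i(r,\kappa_r(i))=\frac1n\,\E\sum_{i,j}a_i(r,j)\le b.
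\end{equation}
Let $M_i(r)$ be the number of resources that $i$ receives in the first $r$ blocks, and let $H(m)\define\E\phi(\Bin(m,\varepsilon))$. The increment $H(m+1)-H(m)$ equals $\frac\varepsilon b\Pr[\Bin(m,\varepsilon)<b]$, so $H$ is nondecreasing and concave. Since $\sum_iM_i(r)\le nbr$,
\begin{equation}\label{eq:jensen}
\sum_iH(M_i(r))\le nH(br).
\end{equation}

Now fix the permutations, draw $\omega$ uniformly, and condition on $D_i(\omega)=r$. The number of times agent $i$ covers $\omega$ is
\[
a_i(r,\kappa_r(i))+\sum_{r'\le r}\ \sum_{j\ne\kappa_{r'}(i)}a_i(r',j)\,\mathbf 1\{\omega_{r',j}=1\},
\]
and the marks in this sum are still independent with probability $\varepsilon$. Replacing a term $a\xi$ by a sum of $a$ independent copies of the mark $\xi$ can only increase the expectation of a concave function. Indeed, $\xi_1+\dots+\xi_a$ is the average of $a\xi_1,\dots,a\xi_a$, so Jensen's inequality applies. As $\phi$ is also nondecreasing and $(1/b)$-Lipschitz, the conditional expectation of $\phi$ of the count is at most $a_i(r,\kappa_r(i))/b+H(M_i(r))$.

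We have $\Pr_\omega[D_i(\omega)=r]=\varepsilon(1-\varepsilon)^{r-1}$ for all permutations. Summing over agents and using \eqref{eq:own} and \eqref{eq:jensen},
\[
\frac{\E[\alg]}n\ \le\ \frac1n+(1-\varepsilon)^T+\sum_{r\ge1}\varepsilon(1-\varepsilon)^{r-1}H(br).
\]
This bound also holds after averaging over the algorithm's bits, and hence for some fixed choice of permutations. Let $n,T\to\infty$. The competitive ratio is then at most the last sum, which is $\E\phi(\Bin(bD,\varepsilon))$ for a geometric variable $D$ of mean $1/\varepsilon$.

As $\varepsilon\to0$, the variable $\varepsilon D$ converges in law to a unit exponential $Z$. So $\Bin(bD,\varepsilon)$ converges in law to a Poisson variable $N$ with random mean $bZ$. This $N$ is geometric, with $\Pr[N\ge j]=(b/(b+1))^j$. Finally,
\[
\E\phi(N)=\frac1b\sum_{j=1}^b\Bigl(\frac b{b+1}\Bigr)^j=1-\Bigl(1+\frac1b\Bigr)^{-b}.
\]
Theorem~\ref{thm:adwords} gives the matching guarantee.
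\end{proof}

\appendix

\section{Standard Facts}

\begin{fact}[Augmentation \cite{HH02}]\label{fact:aug}
Let $P$ be a discrete polymatroid on $E$, and let $y,z\in P$ with $y(E)<z(E)$. Then some $e\in E$ has $z(e)>y(e)$ and $y+\chi_e\in P$.
\end{fact}

\begin{fact}[Farkas' Lemma]\label{fact:farkas}
A finite system $A\pi\le u$ has no real solution if and only if some $\lambda\ge0$ has $\lambda^\top A=0$ and $\lambda^\top u<0$.
\end{fact}

\begin{fact}[Karamata's Inequality \cite{MOA11}]\label{fact:karamata}
Suppose that $x$ is majorized by $y$: the vectors have equal length and equal sum, and for each $j$ the $j$ largest entries of $x$ add up to at most those of $y$. Then $\sum_ih(x_i)\ge\sum_ih(y_i)$ for every concave $h$.
\end{fact}

A monotone set function with $f(\emptyset)=0$ is \emph{gross substitutes} if it has the following property. Whenever $S$ maximizes $f(S)-p(S)$ and some prices in $p$ are raised, some new maximizer contains every item of $S$ whose price did not change.

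\begin{fact}[Gross Substitutes \cite{LLN06,Mur03}]\label{fact:gs}
Gross substitutes valuations are submodular. If $f$ and $g$ are gross substitutes, so is $S\mapsto\max_{A\subseteq S}\{f(A)+g(S\setminus A)\}$.
\end{fact}

\section{Further Exact Ratios}\label{app:more}
We call a valuation on multisets submodular, or gross substitutes, if it has that property on every finite multiset when copies are treated as distinct items. All valuations here are monotone and vanish on $\emptyset$. We write $f(x\mid S)\define f(S+x)-f(S)$.

For a valuation $f$, let $F_j(S)$ be the largest total value obtained by dividing $S$ among $j$ members with valuation $f$, and let $F_0=0$.

\begin{proposition}[Teams]
For every integer $b\ge1$, the optimal deterministic ratio for the valuations $F_b$ with $f$ gross substitutes is $1-(1+1/b)^{-b}$.
\end{proposition}
\begin{proof}
Put $q=b/(b+1)$, $\gamma_j=q^{b-j}/(b+1)$ and $\Phi=\sum_{j=1}^b\gamma_jF_j$. Use the rule $\pi(s,x)=\Phi(x\mid s)$. By Fact~\ref{fact:gs}, every $F_j$ is submodular.

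Fix a record $(\sigma,\tau)$, and divide $\bar\tau$ optimally into $A_1,\dots,A_b$. For all $j,l\in[b]$,
\[
f(A_l)+F_{j-1}(\sigma)\ \le\ F_j(\sigma+A_l)\ \le\ F_j(\sigma)+\sum_{x\in A_l}F_j(x\mid\sigma).
\]
Summing over $l$ gives
\[
F_b(\bar\tau)\le b\bigl(F_j(\sigma)-F_{j-1}(\sigma)\bigr)+\sum_{x\in\bar\tau}F_j(x\mid\sigma).
\]
Multiply by $\gamma_j$ and sum over $j$. We have $\sum_j\gamma_j=1-q^b$, and $\sum_j\gamma_j\bigl((b+1)F_j-bF_{j-1}\bigr)$ telescopes to $F_b$. Hence
\[
(1-q^b)F_b(\bar\tau)\ \le\ F_b(\sigma)-\Phi(\sigma)+\sum_{x\in\bar\tau}\Phi(x\mid\sigma)\ \le\ F_b(\sigma)-\pi(\acc(\sigma))+\pi(\tau).
\]
So $\pi$ is a certificate. The case $f(S)=\min\{1,|S|\}$ is $b$-matching, where no deterministic algorithm has a larger ratio \cite{KP00}.
\end{proof}

A submodular valuation has \emph{curvature at most $c$} if $f(x\mid S)\ge(1-c)f(\{x\})$ for all $x$ and $S$.

\begin{proposition}[Bounded Curvature]
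For $c\in[0,1]$, the optimal deterministic ratio for submodular valuations of curvature at most $c$ is $1-c/2$.
\end{proposition}
\begin{proof}
Let $\ell(S)=(1-c)\sum_{x\in S}f(\{x\})$. Then $g\define f-\ell$ is monotone and submodular, and $\ell\ge(1-c)f$. Use the rule $\pi(s,x)=\frac12g(x\mid s)+\ell(\{x\})$. For every record,
\[
f(\sigma)-\pi(\acc(\sigma))+\pi(\tau)\ \ge\ \tfrac12\Bigl(g(\sigma)+\sum_{x\in\bar\tau}g(x\mid\sigma)\Bigr)+\ell(\bar\tau)\ \ge\ \tfrac12g(\bar\tau)+\ell(\bar\tau)\ \ge\ \Bigl(1-\frac c2\Bigr)f(\bar\tau).
\]
For the converse, take one label, the valuation $f(S)=c\min\{1,|S|\}+(1-c)|S|$, and the bundle lottery whose bundles have one entry. As its depth grows, $\E f(\bar\tau)\to1$ and $\E|\sigma|\to1$, while $\Pr[|\sigma|\ge1]=1/2$. So $\E f(\sigma)\to1-c/2$.
\end{proof}

In \emph{generalized assignment with fractional disposal}, a label $x$ has a size $\delta_x\in(0,R]$ and a value $w_x\ge0$. An agent's valuation is the best value of a fractional knapsack of capacity $1$ filled from her resources. Each resource is still assigned whole to one agent.

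\begin{proposition}[Generalized Assignment]
The optimal deterministic ratio for generalized assignment with fractional disposal is $\rho(R)$.
\end{proposition}
\begin{proof}
Filling the knapsack in order of density shows that
\[
f(S)=\int_0^\infty\min\Bigl\{1,\ \sum_{x\in S}\delta_x\mathbf 1\{w_x>t\delta_x\}\Bigr\}\,dt.
\]
For each $t$, the integrand is $R$-budgeted, and so has the certificate $\pi_t$ from the proof of Theorem~\ref{thm:adwords}. For fixed $(s,x)$, the value $\pi_t(s,x)$ is a step function of $t$ that vanishes for $t\ge w_x/\delta_x$. Integrating \eqref{eq:cert} shows that $\int_0^\infty\pi_t\,dt$ certifies $f(\sigma)-\rho(R)f(O)$. The case $w_x=\delta_x$ is AdWords, in which zero bids play no role, so no larger ratio is possible.
\end{proof}

\section{AI Disclosure}
This paper, including its proofs, was written by Claude, an AI system. The proofs have not been checked by a proof assistant or a human referee.

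\end{document}
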